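\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{property}[theorem]{Property}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Rebuild}{\textnormal{\textsc{Rebuild}}}
\newcommand{\Clean}{\textnormal{\textsc{Clean}}}
\newcommand{\Fill}{\textnormal{\textsc{Fill}}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Deterministic Dynamic Set Cover in $O(f/\epsilon)$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
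\maketitle

\begin{abstract}
We show how to maintain a $(1+\epsilon)f$-approximate minimum cost set cover under insertions and deletions of elements, deterministically, in $O(f/\epsilon)$ {\em worst-case} time per update. Here $f$ bounds the number of sets that contain an element. The update time depends neither on the number $n$ of elements nor on the ratio $C$ between the largest and the smallest cost. For constant $\epsilon$, it is within a constant factor of the time needed to read an insertion. For $f=2$, it gives a $(2+\epsilon)$-approximate weighted vertex cover in $O(1/\epsilon)$ worst-case update time.

Bhattacharya, Henzinger and Nanongkai [FOCS'19] obtained this approximation ratio in $O(f\log(Cn)/\epsilon^2)$ amortized time. The best amortized bounds since then, due to Bukov, Solomon and Zhang [SODA'25], are $O_\epsilon(f\log f+f\log C)$ deterministically and $O_\epsilon(f\log^* f+f\log C)$ with randomization. The best worst-case bound, due to Solomon, Uzrad and Zhang [FOCS'24], is $O(f\log n/\epsilon^2)$.

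We use the primal-dual hierarchy with lazy rebuilding, and add two ingredients. The first is a rule for placing a new element, which guarantees that the first rebuild to reach the element can give it its full dual weight. The second is a schedule for running rebuilds in the background, which loses only a constant factor however many of them are pending.
\end{abstract}

\newpage
\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

An instance of set cover consists of a universe $\E$ of elements and a family $\cS$ of $m$ sets. Every set $s$ has a cost $c_s$, normalized so that
\begin{equation}
\label{eq:cost}
1/C\le c_s\le 1 \quad\text{for all } s\in\cS .
\end{equation}
A family $\cI\subseteq\cS$ is a {\em set cover} if every element lies in a member of $\cI$. Its cost is $c(\cI)=\sum_{s\in\cI}c_s$, and $OPT$ denotes the least cost of a set cover. We call $\cI$ {\em $\alpha$-approximate} if $c(\cI)\le\alpha\cdot OPT$.

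In the dynamic problem, the sets and their costs are fixed and the universe starts out empty. It then changes through two kinds of {\em updates}.

\smallskip
\noindent {\sc Insert}$(s_1,s_2,\ldots)$: Add an element that lies in exactly the listed sets, and return an identifier for it.

\smallskip
\noindent {\sc Delete}$(e)$: Remove the element with identifier $e$.

\smallskip
\noindent We are given numbers $n\ge2$ and $f$ such that $|\E|\le n$ at all times, and every element lies in at least one and at most $f$ sets. An algorithm has {\em amortized} update time $T$ if it handles the first $t$ updates in total time $tT$, for every $t$. It has {\em worst-case} update time $T$ if it handles each update in time $T$.

We work on a word RAM with multiplication. A word can hold $\log(Cmn/\epsilon)$ bits, as well as the index of the current update. Each cost is a fixed-point number occupying $O(1)$ words.\footnote{Real costs can be rounded up to multiples of a power of two in $(\epsilon/(2C),\epsilon/C]$. This changes each cost by a factor of at most $1+\epsilon$.}

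\paragraph{Perspective:}
For constant $f$, no polynomial-time algorithm achieves a constant ratio below $f$ under the unique games conjecture~\cite{KR08}. An insertion takes $f$ words to specify. The natural goal is therefore a $(1+\epsilon)f$-approximation in $O_\epsilon(f)$ time per update.

The first dynamic algorithms with ratios depending only on $f$ achieved $O(f^2)$ and $O(f^3)$~\cite{BHI15,GKKP17,BCH17}. Abboud~et~al.~\cite{AAGPS19} reached $(1+\epsilon)f$ for unit costs, using randomization. Bhattacharya, Henzinger and Nanongkai~\cite{BHN19} then obtained this ratio deterministically and for general costs, in $O(f\log(Cn)/\epsilon^2)$ amortized time.

Later work improved their theorem in two directions (see Table~\ref{tab:1}). In the amortized setting, Bhattacharya~et~al.~\cite{BHNW21} removed the dependence on $n$ at the price of a second factor of $f$. Bukov, Solomon and Zhang~\cite{BSZ25} reduced that factor to $\log f$, or to $\log^*f$ with randomization, and singled out $O(f)$ as the bound to aim for. All three bounds retain a term $f\log C$. In the worst-case setting, the bound of~\cite{BHNW21} was improved to $O(f\log n/\epsilon^2)$ by Solomon, Uzrad and Zhang~\cite{SUZ24}. To our knowledge, no worst-case bound independent of $n$ was known even for unweighted vertex cover. We attain the goal in both settings.

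\begin{table}[t]
\centering
\small
\begin{tabular}{|c|c|c|c|c|c|}
\hline
\textbf{Reference} & \textbf{Ratio} & \textbf{Update Time} & \textbf{Det.?} & \textbf{Weighted?} & \textbf{Worst case?}\\
\hline
\cite{AAGPS19} & $(1+\epsilon)f$ & $O_\epsilon(f^2\log n)$ & no & no & no\\
\cite{BHN19} & $(1+\epsilon)f$ & $O(f\log(Cn)/\epsilon^2)$ & yes & yes & no\\
\cite{BHNW21} & $(1+\epsilon)f$ & $O(f^2/\epsilon^3+f\log C/\epsilon^2)$ & yes & yes & no\\
\cite{AS21} & $f$ & $O(f^2)$ & no & no & no\\
\cite{BSZ25} & $(1+\epsilon)f$ & $O(f\log f/\epsilon+f/\epsilon^3+f\log C/\epsilon^2)$ & yes & yes & no\\
\cite{BSZ25} & $(1+\epsilon)f$ & $O(f\log^*f/\epsilon^2+f/\epsilon^3+f\log C/\epsilon^2)$ & no & yes & no\\
\hline
\cite{BHNW21} & $(1+\epsilon)f$ & $O(f\log^2(Cn)/\epsilon^3)$ & yes & yes & yes\\
\cite{SUZ24} & $(1+\epsilon)f$ & $O(f\log n/\epsilon^2)$ & yes & yes & yes\\
\textbf{This paper} & $(1+\epsilon)f$ & $O(f/\epsilon)$ & {\bf yes} & {\bf yes} & {\bf yes}\\
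\hline
\end{tabular}
\caption{Dynamic set cover with approximation ratio close to $f$.}
\label{tab:1}
\end{table}

\begin{theorem}
\label{thm:main}
For every $0<\epsilon\le1$, there is a deterministic algorithm that maintains a $(1+\epsilon)f$-approximate set cover $\cI$ in $O(f/\epsilon)$ worst-case update time. After any update, it takes $O(1)$ time to return $c(\cI)$, to test whether a set belongs to $\cI$, or to return a set of $\cI$ that contains a given element. The cover can be listed in $O(1)$ time per set. The preprocessing time and the space are $O((fn+m\log(Cn))\log n)$.
\end{theorem}

As in the earlier worst-case algorithms~\cite{BHNW21,SUZ24}, an update may switch to a cover that was prepared in the background, so the cover is accessed through queries. In the model of~\cite{BHN19}, every update must instead report the sets that enter or leave the cover. There we obtain the same bound, amortized.

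\begin{theorem}
\label{thm:amortized}
For every $0<\epsilon\le1$, there is a deterministic algorithm that maintains a $(1+\epsilon)f$-approximate set cover, and reports every change to it, in $O(f/\epsilon)$ amortized update time.
\end{theorem}

Vertex cover is the case $f=2$, with the vertices as sets and the edges as elements.

\begin{corollary}
A $(2+\epsilon)$-approximate minimum weight vertex cover can be maintained deterministically, under edge insertions and deletions, in $O(1/\epsilon)$ worst-case update time.
\end{corollary}

The previous deterministic bounds for this case were $O(\log n/\epsilon^2)$ in the worst case~\cite{SUZ24} and, for unit weights, $O(1/\epsilon^2)$ amortized~\cite{BK19}.

We do not claim that our dependence on $\epsilon$ is optimal. We also do not bound the number of sets that a single update can change. That measure, the worst-case {\em recourse}, is studied in~\cite{SU26,BCP26,BCFP26,PS26}, where the approximation ratios are $O(f)$ or $O(\log n)$ and the update time bounds are at least $f\log n$.

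\subsection{Technical Overview}

\noindent{\bf Previous Approaches:}
Our starting point is the algorithm of~\cite{BHN19}. It gives the elements dual weights and arranges them in levels, with the weight decreasing geometrically in the level. A deleted element stays behind as a {\em dead} element and keeps its weight. An inserted element is {\em passive}, and typically has weight zero. When an $\epsilon$ fraction of the elements at levels $\le k$ have been deleted, the algorithm lifts the remaining ones to level $k+1$ and reruns a static algorithm from there. We take this framework from~\cite{BHN19}, together with the argument that turns level-by-level counts into a bound on total weight.

The logarithmic loss comes from insertions. When a passive element is lifted to level $k+1$, one of its sets may have no room for its weight. It then stays passive, and may be processed again at every level. The algorithm of~\cite{BHNW21} instead gives a new element its full weight at once, and repairs the overloaded sets locally. One insertion can overload $f$ sets, which leads to the $f^2$ term. The algorithms of~\cite{BSZ25} balance the two strategies by giving a new element the smaller weight of a higher level.

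\paragraph{Our Approach and the Showcase (Amortized Update Time):}
We also place a new element at a higher level than~\cite{BHN19} would, but we give it no weight and we make no local repairs. The level is chosen so that room for the element is guaranteed when that level is rebuilt.

Let the weights at level $k$ lie between $2^{-k}$ and $2^{1-k}$. Let $r_k(s)$ be the part of $c_s$ that is not used by elements above level $k$. We allow a set $s$ to hold at most
\[
2^{k-1}\,r_k(s)
\]
passive elements at level $k$. A new element goes just above the highest level at which one of its sets has exhausted this quota. The quotas grow geometrically, so $s$ has at most $2^kr_k(s)$ passive elements at levels $\le k$. By dual feasibility, it has at most $2^kr_k(s)$ elements of positive weight at those levels. Hence {\em all} of these elements fit into $s$ with weight $2^{-k-1}$ each, and no element is still passive after its first rebuild.

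It remains to cover the new element. We use the set $s$ whose quota was exhausted, say at level $k$, even though the dual weights may be far from paying for $s$. The unpaid amount is at most $r_k(s)$. Since the quota is exhausted, this is $O(2^{-k})$ for each passive element of $s$ at level $k$, counting also the new element. So an insertion at level $k$ harms the approximation no more than a deletion at level $k$ does, up to a constant factor. We record both kinds of harm by leaving one {\em token} per update. We rebuild a prefix of the levels when its tokens number an $\Omega(\epsilon)$ fraction of its elements. Each token pays $O(f/\epsilon)$, once.

\paragraph{The Worst-Case Algorithm (Sketched):}
A large rebuild has to run in the background, on a copy of the hierarchy, as in global rebuilding~\cite{Ove83}. Meanwhile the low levels need smaller rebuilds, so that logarithmically many copies may exist at once. Spending $f$ time on every copy after every update is too slow.

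We let a copy catch up with the updates in batches of halving length, and after each batch we rebuild a correspondingly shorter prefix. A copy that lives for $p$ updates then costs $O(fp/\epsilon)$ in total. We create it only if there are $20p$ tokens for it to remove. The difficulty is that copying duplicates tokens, so that one token can justify several copies. We show that the total lifetime of the copies nevertheless halves with every five levels of nesting. The work arising in any time window is therefore proportional to the length of the window, and it suffices to run the most recent task first.

Batches of geometrically decreasing length are a known deamortization tool (see, e.g.,~\cite{JS21}). Background rebuilds for set cover appear in~\cite{BHNW21,SUZ24}, and the greedy algorithm of~\cite{BCFP26} runs only the lowest of its pending rebuilds. These set cover algorithms all have at least one logarithmic factor in their update time.

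\section{Minimum Set Cover in the Static Setting}
\label{sec:static}

A {\em fractional packing} assigns a weight $w(e)\ge0$ to each $e\in\E$ so that $\sum_{e\in s\cap\E}w(e)\le c_s$ for all $s\in\cS$. We write $w(X)=\sum_{e\in X}w(e)$. Summing the constraints over the sets of an optimal cover gives weak duality.

\begin{lemma}
\label{lem:duality}
Every fractional packing satisfies $w(\E)\le OPT$.
\end{lemma}

We use two standard word RAM tools. Let $\omega$ be the word length.

\begin{fact}[\cite{FW93}]
\label{fact:msb}
The highest and the lowest set bit of a word can be found in $O(1)$ time.
\end{fact}

So we can keep a subset of $\{0,\ldots,O(\omega)\}$ as a bit vector, and find predecessors and successors in it in $O(1)$ time. Given positive fixed-point numbers $x$ and $y$, we can also find the largest $j$ with $2^jx\le y$, or with $2^jx<y$, in $O(1)$ time.

\begin{fact}[{\cite{PD04}; see \cite[Theorem 2 and Section 3]{BCGSVV16} for the worst-case form}]
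\label{fact:sums}
There is a deterministic linear-space data structure for an array of $O(\omega)$ nonnegative word-sized integers that supports each of the following in $O(1)$ worst-case time: change an entry by $\pm1$, return a prefix sum, and find the first prefix whose sum reaches a given value.
\end{fact}

Our static subroutine raises weights until every element lies in a saturated set. It works with given capacities $\rho_s$ in place of the costs. Appendix~\ref{app:static} describes it and proves the following lemma.

\begin{lemma}
\label{lem:fill}
Let $X$ be a set of elements and let $1\le k=O(\omega)$. Suppose that every set $s$ meeting $X$ has a capacity $\rho_s$ with $|s\cap X|\cdot2^{-k}<\rho_s\le1$. In $O(f|X|+1)$ time, the subroutine $\Fill(k,X,\rho)$ computes for every $e\in X$ a level $\ell(e)\in\{1,\ldots,k\}$, a weight $w(e)$ and a set $\sigma(e)\ni e$, such that:
\begin{enumerate}
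\item[(1)] $2^{-\ell(e)}\le w(e)\le2^{1-\ell(e)}$ for every $e\in X$;
\item[(2)] $w(s\cap X)\le\rho_s$ for every set $s$ meeting $X$;
\item[(3)] for every $e\in X$, the elements of $\sigma(e)\cap X$ at levels $\ge\ell(e)$ have total weight exactly $\rho_{\sigma(e)}$.
\end{enumerate}
It outputs the elements in nonincreasing order of level.
\end{lemma}

\section{Our Dynamic Algorithm}
\label{sec:dynamic}

This section defines our data structure, the {\em hierarchy}, and gives the algorithm for Theorem~\ref{thm:amortized}. Section~\ref{sec:worst} uses the same hierarchy with a different rebuilding schedule. Throughout, we fix
\begin{equation}
\label{eq:params}
\delta=\epsilon/12\qquad\text{and}\qquad L=\lceil\log_2(Cn)\rceil+5 .
\end{equation}

\subsection{Classification of elements}

Following~\cite{BHN19}, we classify the elements stored in the hierarchy as {\em active}, {\em passive} or {\em dead}, and denote the three classes by $A$, $P$ and $D$. An element is passive from its insertion until a rebuild makes it active. It is dead from its deletion until a rebuild discards it. Thus $\E=A\cup P$, and we put $\E^*=\E\cup D$. A dead element still counts as a member of its sets. An element that is inserted again counts as a new element.

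Every $e\in\E^*$ has an integer {\em level} $\ell(e)\ge1$ and a {\em weight} $w(e)\ge0$. Every $e\in\E$ is also assigned a set $\sigma(e)\ni e$. The output is
\[
\cI=\{\sigma(e):e\in\E\},
\]
which is a set cover by definition.

\subsection{Residual costs, quotas and tokens}

For $s\in\cS$ and $k\ge0$, define
\[
r_k(s)=c_s-\sum_{e\in s\cap\E^*:\ \ell(e)>k}w(e),
\qquad
b_k(s)=\bigl|\{e\in s\cap\E^*:\ \ell(e)=k,\ w(e)=0\}\bigr| .
\]
The {\em residual cost} $r_k(s)$ is nondecreasing in $k$. We say that level $k$ is {\em closed} for $s$ if
\begin{equation}
\label{eq:closed}
b_k(s)+1>2^{k-1}r_k(s).
\end{equation}
Level $0$ is always closed because $c_s\le1$, and no sufficiently high level is closed. We let $h(s)$ denote the highest level that is closed for $s$.

Every update creates one {\em token} at some level. A token never moves, and it exists until a rebuild removes it. A token at level $k$ has {\em value} $2^{-k}$. It {\em belongs to} the at most $f$ sets containing the element that the update inserted or deleted. We use the following notation.
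\begin{itemize}
\item $\Phi$ is the total value of all tokens.
\item $\Phi_k(s)$ is the total value of the tokens at levels $\ge k$ that belong to $s$. It is used only in the analysis.
\item $T_k$ is the number of tokens at levels $\le k$.
\item $N_k$ is the number of elements of $\E$ at levels $\le k$.
\end{itemize}
A level is {\em occupied} if it holds a token or an element of $\E^*$.

\subsection{The invariants}

The hierarchy satisfies four invariants. All of them hold initially, when there are no elements and no tokens.

\begin{invariant}
\label{inv:weight}
Every $e\in\E^*$ has $w(e)\le2^{1-\ell(e)}$. Active elements have $w(e)\ge2^{-\ell(e)}$, and passive elements have $w(e)=0$. Every set $s$ has $r_0(s)\ge0$.
\end{invariant}

\begin{invariant}
\label{inv:quota}
For every set $s$ and every $k\ge0$, we have $b_k(s)\le2^{k-1}r_k(s)$.
\end{invariant}

\begin{invariant}
\label{inv:token}
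If $e\in\E^*$ has weight zero, then the token of its insertion exists and lies at level $\ell(e)+1$. If $e\in D$, then the token of its deletion exists and lies at level $\ell(e)$.
\end{invariant}

\begin{invariant}
\label{inv:cover}
If $e\in\E$ has $\ell(e)=k$ and $\sigma(e)=s$, then $r_{k-1}(s)\le8\,\Phi_k(s)$.
\end{invariant}

The last invariant says that the weights and tokens at levels $\ge\ell(e)$ pay for $\sigma(e)$. A rebuild of lower levels does not disturb this payment.

\subsection{The dynamic algorithm}
\label{sec:algo}

Figure~\ref{fig:update} shows how an update is applied to the hierarchy. No existing element changes its level or its weight.

\begin{figure}[htbp]
\centerline{\framebox{\begin{minipage}{5.6in}
\begin{tabbing}
00. \ \ \= \kill
{\bf Insertion of $e$:}\\
01. \> Let $\sigma(e)$ be a set $s\ni e$ with the largest value of $h(s)$.\\
02. \> Make $e$ passive, with $\ell(e)\leftarrow h(\sigma(e))+1$ and $w(e)\leftarrow0$.\\
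03. \> Create a token at level $\ell(e)+1$.\\[4pt]
{\bf Deletion of $e$:}\\
04. \> Make $e$ dead, keeping its level and its weight.\\
05. \> Create a token at level $\ell(e)$.
\end{tabbing}
\end{minipage}}}
\caption{Applying an update to the hierarchy.}
\label{fig:update}
\end{figure}

\begin{lemma}
\label{lem:update}
Applying an update preserves Invariants~\ref{inv:weight}--\ref{inv:cover}.
\end{lemma}

\begin{proof}
No residual cost changes and no token is removed. So Invariants~\ref{inv:weight} and~\ref{inv:token} are preserved, and so is Invariant~\ref{inv:cover} for the old elements. A deletion changes no counter $b_k(s)$.

Suppose that $e$ is inserted at level $k$. Every set $s\ni e$ has $h(s)<k$, so level $k$ is not closed for $s$. Hence Invariant~\ref{inv:quota} still holds after $b_k(s)$ grows by one. Now let $s=\sigma(e)$ and $b=b_{k-1}(s)$. Level $k-1$ is closed for $s$, which means that $r_{k-1}(s)<2^{2-k}(b+1)$. By Invariant~\ref{inv:token}, at least $b$ tokens at level $k$ belong to $s$. So does the new token at level $k+1$. Therefore
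\[
8\,\Phi_k(s)\ \ge\ 8\bigl(b\,2^{-k}+2^{-k-1}\bigr)\ =\ 2^{2-k}(2b+1)\ >\ r_{k-1}(s).\qedhere
\]
\end{proof}

\paragraph{When to rebuild:}
The algorithm for Theorem~\ref{thm:amortized} applies each update as above, and then runs the loop in Figure~\ref{fig:loop}. Section~\ref{sec:time} shows that the level sought in line 02 exists.

\begin{figure}[htbp]
\centerline{\framebox{\begin{minipage}{5.6in}
\begin{tabbing}
01. \ \ \= {\sc While} $\Phi>(\epsilon/10)\cdot w(\E)$, or there are more than $n$ tokens:\\
02. \> \ \ \ \ \ \ \= Scan the occupied levels upward to find the smallest $k$ with $T_k>\delta N_k$.\\
03. \> \> Call $\Rebuild(\le k)$.
\end{tabbing}
\end{minipage}}}
\caption{The rebuilding rule of the amortized algorithm.}
\label{fig:loop}
\end{figure}

\subsection{The {\sc Rebuild}$(\le k)$ subroutine}

We call this subroutine only for occupied levels $k$. Section~\ref{sec:rebuild} describes it and proves the three properties below, assuming that the invariants hold before the call.

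\begin{property}
\label{prop:effect}
$\Rebuild(\le k)$ removes all tokens and dead elements at levels $\le k$. It turns every $e\in\E$ at a level $\le k$ into an active element at a level $\le k+1$, with $r_{\ell(e)-1}(\sigma(e))=0$. All other elements and tokens are unchanged.
\end{property}

\begin{property}
\label{prop:inv}
$\Rebuild(\le k)$ preserves Invariants~\ref{inv:weight}--\ref{inv:cover}.
\end{property}

\begin{property}
\label{prop:time}
$\Rebuild(\le k)$ takes $O(f\cdot(N_k+T_k))$ time, where $N_k$ and $T_k$ are measured before the call.
\end{property}

\subsection{Data structures}
\label{sec:ds}

The time bounds for the hierarchy, including Property~\ref{prop:time}, assume that it never holds more than $2n$ tokens. We will verify this for both of our algorithms.

\begin{lemma}
\label{lem:levels}
If there are never more than $2n$ tokens, then every occupied level is at most $L-1$.
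\end{lemma}

\begin{proof}
Invariant~\ref{inv:token} gives $|\E^*|\le3n$. Suppose that level $j$ is closed for $s$, and let $x$ be the number of elements of $\E^*$ above level $j$. Each of them has weight at most $2^{-j}$, so $r_j(s)\ge1/C-x2^{-j}$. By~\eqref{eq:closed},
\[
2^{j-1}/C<b_j(s)+x/2+1\le4n .
\]
Hence $j\le L-3$. Whenever an insertion or a rebuild places $e$ at level $k$, level $k-1$ is closed for $\sigma(e)$ (see Figure~\ref{fig:update} and Property~\ref{prop:effect}). So elements have levels at most $L-2$, and tokens have levels at most $L-1$.
\end{proof}

For each level we store a list of its elements and the number of its tokens. A bit vector marks the occupied levels. Two instances of Fact~\ref{fact:sums} give access to the numbers $N_k$ and $T_k$. We also maintain $\Phi$ and $w(\E)$. For each set $s$ we store:
\begin{itemize}
\item the counters $b_k(s)$, and a bit vector $Z(s)$ of the closed levels $k$ that have $b_k(s)>0$;
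\item a bit vector $B(s)$ of the levels at which $s$ has an element of positive weight, and the value $r_{j-1}(s)$ for every $j\in B(s)$;
\item the number of elements $e\in\E$ with $\sigma(e)=s$.
\end{itemize}
The last counter lets us maintain $\cI$ as a doubly linked list, together with $c(\cI)$. All weights and residual costs arise from the costs and the numbers $2^{-j}$, $j\le L$, by additions and subtractions. So each of them fits in $O(1)$ words. The hierarchy occupies $O(fn+mL)$ words in total.

\begin{lemma}
\label{lem:ds}
Each of $r_k(s)$ and $h(s)$ can be computed in $O(1)$ time. An update can be applied in $O(f)$ time.
\end{lemma}

\begin{proof}
We have $r_k(s)=r_{j-1}(s)$ for the smallest $j>k$ in $B(s)$, and $r_k(s)=c_s$ if there is no such $j$.

Let $g$ be the largest $k\ge0$ with $2^{k-1}r_k(s)<1$. Level $g$ is closed, and every closed level $k$ with $b_k(s)=0$ is at most $g$. Thus $h(s)=\max(Z(s)\cup\{g\})$. To find $g$, let $j=\min B(s)$, with $j=\infty$ if $B(s)$ is empty. For $k>j$ we have $r_k(s)\ge r_0(s)+2^{-j}\ge2^{-j}$, because an element of positive weight is active or was active when it died. Hence $g\le j$. If $j$ is finite and $2^{j-1}r_j(s)<1$, then $g=j$. Otherwise $g$ is the largest $k<j$ with $2^{k-1}r_0(s)<1$, since $r_k(s)=r_0(s)$ for all $k<j$. Fact~\ref{fact:msb} finds it in $O(1)$ time.

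An insertion at level $k$ evaluates $h(s)$, increments $b_k(s)$ and updates bit $k$ of $Z(s)$, for at most $f$ sets $s$. The rest of the bookkeeping for an update also takes $O(f)$ time.
\end{proof}

\section{Analysis of our dynamic algorithm}
\label{sec:analysis}

We first show that if every prefix of the levels has few tokens, then the tokens have small total value.

\begin{lemma}
\label{lem:value}
If $T_k\le\delta N_k$ for all $k\ge1$, then $\Phi\le(\epsilon/10)\cdot w(\E)$.
\end{lemma}

\begin{proof}
Since $2^{-j}=\sum_{k\ge j}2^{-k-1}$, we have
\[
\Phi=\sum_{k\ge1}2^{-k-1}T_k\ \le\ \delta\sum_{k\ge1}2^{-k-1}N_k\ =\ \delta\sum_{e\in\E}2^{-\ell(e)} .
\]
If $e$ is active, then $2^{-\ell(e)}\le w(e)$. If $e$ is passive, then $2^{-\ell(e)}$ is twice the value of the token of its insertion, by Invariant~\ref{inv:token}. So $\Phi\le\delta\,(w(\E)+2\Phi)$. The lemma follows because $\delta/(1-2\delta)\le\epsilon/10$.
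\end{proof}

\subsection{Bounding the update time}
\label{sec:time}

\begin{lemma}
\label{lem:amortized}
The algorithm of Section~\ref{sec:algo} is well defined, and its amortized update time is $O(f/\epsilon)$.
\end{lemma}

\begin{proof}
If $T_k\le\delta N_k$ for all $k$, then there are at most $\delta n$ tokens and Lemma~\ref{lem:value} applies, so the loop in Figure~\ref{fig:loop} stops. Hence line 02 always finds a level $k$, and the smallest such level holds a token. The loop ends with at most $n$ tokens, so there are never more than $n+1\le2n$.

By Invariant~\ref{inv:token}, at most $N_k+T_k$ of the levels $\le k$ are occupied. By Property~\ref{prop:time}, an iteration therefore takes $O(f(N_k+T_k))=O(fT_k/\epsilon)$ time. It removes $T_k$ tokens, and we charge $O(f/\epsilon)$ to each of them. Every update creates one token and takes $O(f)$ further time, by Lemma~\ref{lem:ds}.
\end{proof}

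\subsection{Bounding the approximation ratio}

\begin{lemma}
\label{lem:approx}
If $\Phi\le(\epsilon/10)\cdot w(\E)$, then $c(\cI)\le(1+\epsilon)f\cdot w(\E)\le(1+\epsilon)f\cdot OPT$.
\end{lemma}

\begin{proof}
Let $s=\sigma(e)$ for some $e\in\E$ at level $k$. Invariant~\ref{inv:cover} gives
\[
c_s\ \le\ w(s\cap\E^*)+r_{k-1}(s)\ \le\ w(s\cap\E^*)+8\,\Phi_1(s).
\]
Each element and each token belongs to at most $f$ sets. Summing over $s\in\cI$, we get
\[
c(\cI)\le f\cdot\bigl(w(\E)+w(D)+8\Phi\bigr).
\]
By Invariants~\ref{inv:weight} and~\ref{inv:token}, a dead element weighs at most twice the value of the token of its deletion. So $w(D)\le2\Phi$, and $c(\cI)\le f\,(w(\E)+10\Phi)\le(1+\epsilon)f\cdot w(\E)$. Finally, the weights on $\E$ form a fractional packing because $r_0(s)\ge0$ for all $s$, and Lemma~\ref{lem:duality} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amortized}]
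The hypothesis of Lemma~\ref{lem:approx} holds whenever the loop in Figure~\ref{fig:loop} ends. Lemma~\ref{lem:amortized} bounds the time. The list $\cI$ is changed one set at a time, so the changes can be reported within the same bound.
\end{proof}

\section{From Amortized to Worst-Case Update Time}
\label{sec:worst}

Define the {\em rank} of a token at level $k$ to be $N_k$. For real $x\ge0$, let $\tau(x)$ be the number of tokens of rank at most $x$. The operation $\Clean(x)$ calls $\Rebuild(\le k)$ for the highest level $k$ that holds a token of rank at most $x$. It does nothing if there is no such token. This section uses the hierarchy only through the next lemma, whose time bounds again assume at most $2n$ tokens.

\begin{lemma}
\label{lem:interface}
The hierarchy has the following properties.
\begin{enumerate}
\item[(1)] Applying an update takes $O(f)$ time. It creates one token and changes the rank of every other token by at most one.
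\item[(2)] For an integer $x\ge1$, $\Clean(x)$ takes $O(f\cdot(x+\tau(x)))$ time. It removes exactly the tokens of rank at most $x$, and does not change the rank of any other token.
\item[(3)] For an integer $x$, the number $\tau(x)$ can be computed in $O(1)$ time.
\item[(4)] If $\tau(x)\le\delta x$ for all $x\ge0$, then $\cI$ is $(1+\epsilon)f$-approximate.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Figure~\ref{fig:update} and Lemma~\ref{lem:ds}. By Fact~\ref{fact:sums}, we can find the largest $k'\le L$ with $N_{k'}\le x$ in $O(1)$ time. Then $\tau(x)=T_{k'}$, which proves (3). One more search finds the level $k$ used by $\Clean(x)$. It has $N_k\le x$ and $T_k=\tau(x)$. By Property~\ref{prop:effect}, the rebuild leaves $N_j$ unchanged for every $j\ge k+1$. Together with Property~\ref{prop:time}, this proves (2). For (4), note that $T_k\le\tau(N_k)\le\delta N_k$ for all $k$, and apply Lemmas~\ref{lem:value} and~\ref{lem:approx}.
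\end{proof}

\subsection{The schedule}

We keep one {\em main} hierarchy, which answers all queries, and some background {\em copies}. Each copy has a {\em deadline}, at which it replaces the main hierarchy. Section~\ref{sec:memory} shows how to create a copy, and how to carry out the replacement, in $O(1)$ time. Until then we take this for granted.

Let
\begin{equation}
\label{eq:Q}
Q=\lceil1200/\epsilon\rceil,\qquad\text{so that}\qquad100/Q\le\delta .
\end{equation}
We number the updates $1,2,\ldots$, and call the handling of update $t$ {\em step $t$}. Let $p(t)$ be the largest power of two that divides $t$. Figure~\ref{fig:step} describes step $t$. The budget $\Gamma=O(fQ)$ is fixed in Lemma~\ref{lem:deadline}. The algorithm keeps a log of the last $n$ updates, from which the tasks read.

\begin{figure}[htbp]
\centerline{\framebox{\begin{minipage}{5.9in}
\begin{tabbing}
01. \ \ \= {\sc If} some copy has deadline $t$, {\sc Then} it replaces the main hierarchy.\\
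02. \> Apply update $t$ to the main hierarchy, and call $\Clean(Q)$ on it.\\
03. \> $p\leftarrow p(t)$.\\
04. \> {\sc If} no copy has deadline $t+p$, and $\tau(Qp)\ge20p$ in the main hierarchy, {\sc Then}\\
\> \ \ \ \ \ \ \= create a copy of the main hierarchy, with deadline $t+p$.\\
05. \> {\sc If} some copy now has deadline $t+p$, {\sc Then} release the following {\em task} of {\em size} $p$:\\
\> \> apply to that copy, in order, the updates $\le t$ that it has not yet received,\\
\> \> and then call $\Clean(Qp)$ on it.\\
06. \> Execute up to $\Gamma$ instructions of the unfinished tasks, always working on the\\
\> most recently released one.
\end{tabbing}
\end{minipage}}}
\caption{Step $t$ of the worst-case algorithm.}
\label{fig:step}
\end{figure}

We first analyze the {\em ideal execution}, in which every task is completed at the moment of its release. Lemma~\ref{lem:deadline} will show that the real execution produces the same main hierarchies.

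\paragraph{Spans:}
A {\em dyadic interval} is an interval $[z,z+2^i)$ of integers, where $z\ge0$ is a multiple of $2^i$. Two dyadic intervals are either nested or disjoint. A copy created in step $a$ has deadline $d=a+p(a)$, and we call the dyadic interval $[a,d)$ its {\em span}. Different copies have different starting steps and different deadlines. If $a<u<d$, then $p(u)=p(u-a)$, and this number divides $d-u$. Hence
\begin{equation}
\label{eq:dyadic}
p(u)\le d-a\quad\text{and}\quad u+p(u)\le d\qquad\text{for every } u \text{ in a span } [a,d).
\end{equation}
A copy whose span has length $p$ receives tasks of sizes $p,p/2,\ldots,1$. They are released in steps $d-p,\ d-p/2,\ \ldots,\ d-1$. So the copy has received exactly the updates $1,\ldots,d-1$ when it replaces the main hierarchy.

\paragraph{Histories:}
Let $H_t$ be the state of the main hierarchy after line 02 of step $t$, and let $H_0$ be the empty hierarchy. Every state has a {\em history}: the sequence of updates and calls to $\Clean$ that produced it from $H_0$. A new copy inherits the history of the main hierarchy. A state {\em descends from} every state that occurs in its history, including itself.

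In every hierarchy, we refer to the token created by update $u$ as {\em token $u$}. Along one history, token $u$ is created once, and it does not return after it is removed.

\begin{claim}
\label{cl:descend}
Let $t\ge0$.
\begin{enumerate}
\item[(1)] If $u\le t$ and no span $[a,d)$ has $a<u<d\le t$, then $H_t$ descends from $H_u$.
\item[(2)] If $t$ lies in a dyadic interval that starts at $z$, then $H_t$ descends from $H_z$.
\item[(3)] If a span is maximal under inclusion among the spans with deadline at most $t$, then $H_t$ descends from every state of its copy.
\end{enumerate}
\end{claim}

\begin{proof}
We prove (1) by induction on $t$. Let $t>u$. If no copy has deadline $t$, then $H_t$ descends from $H_{t-1}$. Otherwise there is a span $[a,t)$, and $H_t$ descends from $H_a$, where $a\ge u$ by assumption. The induction hypothesis applies in both cases.

For (2), a span $[a,d)$ with $a<z<d$ contains both $z-1$ and $z$. So it contains the whole dyadic interval, and $d>t$. Now apply (1) with $u=z$.

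For (3), let the span be $[a,d)$. A span $[a',d')$ with $a'<d<d'\le t$ would contain both $d-1$ and $d$, and would thus properly contain $[a,d)$. So no such span exists, and $H_t$ descends from $H_d$ by (1). In turn, $H_d$ descends from every state of the copy.
\end{proof}

\subsection{Bounding the approximation ratio}

\begin{lemma}
\label{lem:fresh}
In every state $H_t$, we have $\tau(x)\le100\,x/Q$ for all $x\ge0$.
\end{lemma}

\begin{proof}
For $x\le Q$ we have $\tau(x)=0$ by line 02. Let $x>Q$, and let $p$ be the power of two with $2x/Q\le p<4x/Q$. We claim that $H_t$ descends, through fewer than $3p$ updates, from a state $H$ in which $\tau(Qp)<20p$.

If $t<2p$, take $H=H_0$. Otherwise let $u$ be the largest odd multiple of $p$ with $u+p\le t$. Then $p(u)=p$ and $u>t-3p$. There are two cases.

\smallskip
\noindent{\em Case 1: $u$ lies in a span with deadline at most $t$.} Let $[a,d)$ be the largest such span. By~\eqref{eq:dyadic}, its copy receives a task of size $p$ in step $d-p\ge u$. Let $H$ be the state of the copy after that task, in which $\tau(Qp)=0$. By Claim~\ref{cl:descend}(3), $H_t$ descends from $H$.

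\smallskip
\noindent{\em Case 2: there is no such span.} By Claim~\ref{cl:descend}(1), $H_t$ descends from $H_u$. No copy has deadline $u+p$ at the end of step $u$, since its span would contain $u$. By line 04, this means that $\tau(Qp)<20p$ in $H_u$. Take $H=H_u$.

\smallskip
This proves the claim. Consider a token of rank at most $x$ in $H_t$. By Lemma~\ref{lem:interface}, either it was created after $H$, or its rank in $H$ was at most $x+3p\le Qp$. So in $H_t$ we have $\tau(x)\le3p+20p\le92\,x/Q$.
\end{proof}

By~\eqref{eq:Q} and Lemma~\ref{lem:interface}(4), the cover in every state $H_t$ is $(1+\epsilon)f$-approximate.

\subsection{Bounding the update time}

\begin{lemma}
\label{lem:cost}
Every span has length at most $n$, and no hierarchy ever holds more than $2n$ tokens. Lines 01--05 take $O(fQ)$ time, not counting the execution of the task. There is an absolute constant $\gamma$ such that a task of size $p$ takes at most $\gamma fQp$ instructions.
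\end{lemma}

\begin{proof}
All ranks are at most $n$. So each $H_t$ has at most $\delta n$ tokens, by Lemma~\ref{lem:fresh}. By line 04, a span of length $p$ has $20p\le\delta n$. Every state therefore descends from some $H_a$ through at most $n$ updates, and holds at most $2n$ tokens. Thus the time bounds of Lemma~\ref{lem:interface} apply.

Consider a task of size $p$. If it is the first task of its copy, then it applies no update, and $\tau(Qp)\le100p$ by Lemma~\ref{lem:fresh}. Otherwise it applies $p$ updates to a state in which all ranks exceed $2Qp$, after which $\tau(Qp)\le p$. In both cases the task takes $O(fQp)$ time.

It remains to bound $\tau(Q)$ just before the call to $\Clean(Q)$ in line 02. If no copy has deadline $t$, then the state is $H_{t-1}$ followed by one update, and $\tau(Q)\le100(Q+1)/Q+1$. Suppose that some copy has deadline $t$. No span has length one, because $\tau(Q)=0$ whenever line 04 is reached. So this copy underwent $\Clean(2Q)$ two updates earlier, and $\tau(Q)\le2$.
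\end{proof}

The next lemma bounds the total amount of background work.

\begin{lemma}
\label{lem:demand}
For every dyadic interval $I$, the spans properly contained in $I$ have total length at most $10\,|I|$.
\end{lemma}

For a span $F=[a,d)$, we call the tokens of rank at most $Q|F|$ in $H_a$ the {\em witnesses} of $F$. By line 04 there are at least $20|F|$ of them, and the first task of the copy removes all of them. The following claim says that a witness can be used again later only if an enclosing copy recreates it.

\begin{claim}
\label{cl:reuse}
Suppose that token $u$ is a witness of two spans $F=[a,d)$ and $F'=[a',d')$ with $d\le a'$. Then there is a span $G=[a_G,d_G)$ that properly contains $F$ and has $a_G<u<d_G\le a'$.
\end{claim}

\begin{proof}
Let $G=[a_G,d_G)$ be the largest span that contains $F$ and has $d_G\le a'$. It exists because $F$ itself qualifies. We have $u\le a<d_G$. It suffices to prove that $a_G<u$, for this also shows that $G\ne F$.

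Suppose that $u\le a_G$. By Claim~\ref{cl:descend}(2), $H_a$ descends from $H_{a_G}$. Token $u$ is present in $H_a$, so it is present in $H_{a_G}$, where its rank is at most $Q|F|+(a-a_G)$. This bound equals $Q|G|$ if $G=F$. Otherwise it is at most $Q|G|/2+|G|\le Q|G|$. So the first task of the copy with span $G$ removes token $u$. By Claim~\ref{cl:descend}(3), $H_{a'}$ descends from the resulting state, and hence does not contain token $u$. This contradicts the assumption that $u$ is a witness of $F'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:demand}]
We use induction on $|I|$. The case $|I|=1$ is trivial. Let $I$ start at $z$. Define the {\em depth} of a span $F\subsetneq I$ as the number of spans $G$ with $F\subseteq G\subsetneq I$. Spans of equal depth are disjoint. Let $\mathcal F$ be the family of spans of depth $5$. Each of them has length at most $|I|/32$. We show that
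\begin{equation}
\label{eq:half}
\sum_{F\in\mathcal F}|F|\le|I|/2 .
\end{equation}

Suppose that token $u$ is a witness of $F_1,\ldots,F_q\in\mathcal F$, listed from left to right. For $i<q$, apply Claim~\ref{cl:reuse} to $F_i$ and $F_{i+1}$, and let $G_i$ be the resulting span. It properly contains $F_i$ and is disjoint from $F_{i+1}$. So it is properly contained in $I$, and its depth is at most $4$. The spans $G_1,\ldots,G_{q-1}$ have strictly increasing deadlines, and all of them contain $u$. Their depths are therefore distinct, and $q\le5$. Moreover, if $q\ge2$, then $G_1$ starts before $u$, and so $u>z$.

Thus a token $u>z$ is a witness of at most five members of $\mathcal F$, and a token $u\le z$ is a witness of at most one. There are fewer than $|I|$ witnesses of the first kind. By Claim~\ref{cl:descend}(2), a witness of the second kind is present in $H_z$, with rank at most $Q|I|/32+|I|$. By Lemma~\ref{lem:fresh}, there are at most $(100/32+100/Q)\,|I|\le4|I|$ such tokens. Counting pairs of a span and a witness, we get
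\[
20\sum_{F\in\mathcal F}|F|\ \le\ 5|I|+4|I| ,
\]
which proves~\eqref{eq:half}.

The spans of depth at most $5$ have total length at most $5|I|$. Every deeper span is properly contained in a member of $\mathcal F$. By the induction hypothesis and~\eqref{eq:half}, the deeper spans have total length at most $10\cdot|I|/2$.
\end{proof}

The {\em window} of a task of size $p$ released in step $t$ is the dyadic interval $[t,t+\lceil p/2\rceil)$. In the first step after the window, the copy receives its next task (if $p\ge2$) or replaces the main hierarchy (if $p=1$).

\begin{lemma}
\label{lem:deadline}
Let $\Gamma=22\gamma fQ$. In the real execution, every task is finished by the end of the last step of its window. Consequently, the states $H_t$ are the same as in the ideal execution.
\end{lemma}

\begin{proof}
As long as no task has missed its window, every task starts from the same state as in the ideal execution, and so does line 02 of every step. Suppose that the first miss occurs for a task of size $p$ released in step $t$, with window $W$. This task is unfinished throughout $W$. So line 06 executes $\Gamma|W|$ instructions during $W$, all of them on tasks released during $W$.

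Consider a task released in a step $u\in W$ with $u>t$, and let $F$ be the span of its copy. Then $0<u-t<p/2$ and $p(u)=p(u-t)$. So the deadline of $F$, which is $u+p(u)$, is at most $t+p/2$. If $F$ contained $t$, then by~\eqref{eq:dyadic} its deadline would be at least $t+p$. Hence $F$ is properly contained in $W$.

The sizes of the tasks of one copy sum to less than twice the length of its span. By Lemma~\ref{lem:demand}, the tasks released during $W$ have total size at most $p+20|W|\le22|W|$. By Lemma~\ref{lem:cost}, they need at most $\Gamma|W|$ instructions in total. So all of them are finished by the end of $W$, a contradiction.
\end{proof}

\subsection{Copying a hierarchy in constant time}
\label{sec:memory}

We regard a hierarchy as an array of memory cells, and we keep all versions of a cell together. This is the fat node idea of~\cite{DSST89}. Because the spans are dyadic, we can locate the right version in constant time.

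\begin{lemma}
\label{lem:memory}
The main hierarchy and the copies can be stored so that each of the following takes $O(1)$ worst-case time: the replacement in line 01, the creation of a copy in line 04, and reading or writing a cell of any hierarchy. The representation uses $O(\log n)$ words per cell.
\end{lemma}

\begin{proof}
Let $J=\lceil\log_2n\rceil$. A copy whose span has length $2^i$ uses {\em slot} $i\le J$. Slot $J+1$ is a sentinel that is always in use. The spans of the existing copies are nested, so their slots are distinct. A new copy takes a slot below all slots in use. The copy that replaces the main hierarchy is always the one in the lowest slot. We keep the slots in use in a bit vector, and we keep the deadlines in an array indexed by slot.

For every cell we store entries $M[i]$ and $V[i]$ for each slot $i$, with bit vectors that mark which entries are {\em defined}. Initially only $M[J+1]$ is defined. We first give rules in which a replacement visits every cell.
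\begin{itemize}
\item The main hierarchy reads $M[i]$ for the lowest $i$ at which this entry is defined. It writes to $M[i]$ for the lowest slot $i$ in use.
\item The copy in slot $i$ writes to $V[i]$. It reads $V[i]$ if this entry is defined, and otherwise it reads the lowest defined $M[j]$ with $j>i$.
\item Creating a copy changes no cell.
\item When the copy in slot $i$ replaces the main hierarchy, let $i^+$ be the next slot in use above $i$. If $V[i]$ is defined, set $M[i^+]\leftarrow V[i]$. Then make $M[i]$ and $V[i]$ undefined.
\end{itemize}
Entries are defined only for slots in use. While a copy is in slot $i$, no entry $M[j]$ with $j>i$ changes. So the copy sees the main hierarchy as it was when the copy was created, overlaid with its own writes. After the replacement, the main hierarchy sees exactly these values. Hence the rules are correct.

We now postpone the effect of replacements on a cell until its next access. The cell stores the step $t_0$ of its last access, and the set $U$ of slots that were in use at that access. Suppose that it is next accessed in step $t$. All accesses in a step come after line 01. So the copy that was in a slot $i\in U\setminus\{J+1\}$ has reached its deadline if and only if $\lfloor t/2^i\rfloor\ne\lfloor t_0/2^i\rfloor$. This holds if and only if $2^i$ is at most the bitwise exclusive or of $t$ and $t_0$.

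Copies created after the last access have no defined entries in this cell, so their replacements do not affect it. If no copy from $U$ has reached its deadline, there is nothing to do. Otherwise let $i$ be the highest slot of such a copy, and let $i^+$ be its successor in $U$. The replacements from lower slots affect only entries $M[j]$ with $j\le i$ and $V[j]$ with $j<i$. The net effect is therefore to set $M[i^+]\leftarrow V[i]$ if $V[i]$ is defined, and then to make all entries with index at most $i$ undefined. By Fact~\ref{fact:msb}, this and the access itself take $O(1)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:deadline}, \ref{lem:fresh} and~\ref{lem:interface}(4), the main hierarchy holds a $(1+\epsilon)f$-approximate cover after every step. By~\eqref{eq:dyadic}, only the copy in the lowest slot can have one of the deadlines tested in Figure~\ref{fig:step}, so these tests take $O(1)$ time. We keep the unfinished tasks on a stack, each with its $O(1)$ registers. The working space of a task lies in the cells of its copy. By Lemma~\ref{lem:cost}, the log contains every update that a task needs.

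By Lemmas~\ref{lem:cost} and~\ref{lem:memory}, a step takes $O(fQ+\Gamma)=O(f/\epsilon)$ time. Queries read the data structures of Section~\ref{sec:ds} in the main hierarchy. There are $O(fn+mL)$ cells of $O(\log n)$ words each, and they can be initialized in linear time.
\end{proof}

\section{Describing the {\sc Rebuild}$(\le k)$ subroutine}
\label{sec:rebuild}

Let $X$ be the set of elements of $\E$ at levels $\le k$ just before the call. The subroutine has three steps.

\medskip
\noindent{\bf Step 1:} Go through the occupied levels $\le k$ and take all their elements and tokens out of the hierarchy. For each such element $e$ and each set $s\ni e$, set $b_{\ell(e)}(s)\leftarrow0$ and clear bit $\ell(e)$ of $B(s)$ and of $Z(s)$. Discard the dead elements and the tokens. This step does not change $r_k(s)$ for any set $s$.

\medskip
\noindent{\bf Step 2:} Call $\Fill(k+1,X,\rho)$ with $\rho_s=r_k(s)$.

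\medskip
\noindent{\bf Step 3:} Put the elements of $X$ back as active elements, in nonincreasing order of level, with the values $\ell(e)$, $w(e)$ and $\sigma(e)$ computed in Step 2.

\medskip
The following claim shows that Lemma~\ref{lem:fill} applies in Step 2. This is where the quotas are used.

\begin{claim}
\label{cl:fit}
Every set $s$ that meets $X$ has $|s\cap X|\cdot2^{-(k+1)}<r_k(s)\le1$.
\end{claim}

\begin{proof}
Consider the state before the call. The elements of $s$ at levels $\le k$ have total weight $r_k(s)-r_0(s)\le r_k(s)$, and each active one weighs at least $2^{-k}$. So $|s\cap X\cap A|\le2^kr_k(s)$. By Invariant~\ref{inv:quota} and the monotonicity of $r_j(s)$,
\[
|s\cap X\cap P|\ \le\ \sum_{j=1}^kb_j(s)\ \le\ \sum_{j=1}^k2^{j-1}r_j(s)\ \le\ (2^k-1)\,r_k(s).
\]
Hence $1\le|s\cap X|\le(2^{k+1}-1)\,r_k(s)$. In particular $r_k(s)>0$, and the strict inequality follows. Finally, $r_k(s)\le c_s\le1$.
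\end{proof}

\subsection{Justifying Properties~\ref{prop:effect}, \ref{prop:inv} and~\ref{prop:time}}

\begin{proof}[Proof of Property~\ref{prop:effect}]
Let $e\in X$ receive level $j\le k+1$, and let $s=\sigma(e)$. After the call, all elements outside $X$ lie at levels $\ge k+1\ge j$, and those in $s$ have total weight $c_s-\rho_s$. By Lemma~\ref{lem:fill}(3), the elements of $s\cap X$ at levels $\ge j$ have total weight $\rho_s$. So $r_{j-1}(s)=0$. The other assertions are immediate from the description.
\end{proof}

\begin{proof}[Proof of Property~\ref{prop:inv}]
Invariant~\ref{inv:weight} follows from parts (1) and (2) of Lemma~\ref{lem:fill}. The only change above level $k$ is that level $k+1$ may gain active elements. Hence $r_k(s)$ does not increase, and for $j>k$ none of $r_j(s)$, $b_j(s)$ and $\Phi_j(s)$ changes.

Invariant~\ref{inv:quota} therefore still holds at the levels $j>k$. At the levels $j\le k$, it holds because $b_j(s)=0$ and $r_j(s)\ge r_0(s)\ge0$. The remaining dead elements and elements of weight zero lie above level $k$, and so do their tokens. This gives Invariant~\ref{inv:token}.

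Consider Invariant~\ref{inv:cover}. For $e\in X$, its left side is zero by Property~\ref{prop:effect}. For $e\in\E\setminus X$ we have $\ell(e)>k$, so its left side has not increased and its right side is unchanged.
\end{proof}

\begin{proof}[Proof of Property~\ref{prop:time}]
By Invariant~\ref{inv:token}, there are at most $T_k$ dead elements at levels $\le k$. Step 1 spends $O(f)$ time per element and $O(1)$ time per token. Step 2 takes $O(fN_k+1)$ time by Lemmas~\ref{lem:ds} and~\ref{lem:fill}, since $k+1\le L$ by Lemma~\ref{lem:levels}.

When Step 3 puts back an element $e$ at level $j$, no element lies below level $j$. For each $s\ni e$, we read $r_0(s)$, add $j$ to $B(s)$, and store $r_0(s)-w(e)$ as the value of $r_{j-1}(s)$. No other stored residual cost changes. The vector $Z(s)$ remains correct, because $b_i(s)=0$ for $i\le k$, while $b_i(s)$ and $r_i(s)$ are unchanged for $i>k$. The other data structures take $O(1)$ time per element. So Step 3 takes $O(fN_k)$ time. Finally, $N_k+T_k\ge1$ because level $k$ is occupied.
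\end{proof}

\appendix

\section{A Static Primal-Dual Algorithm with Doubling Weights}
\label{app:static}

Here we prove Lemma~\ref{lem:fill}. Call a set $s$ {\em tight} if $w(s\cap X)=\rho_s$. Figure~\ref{fig:fill} gives the algorithm. We first prove that it is correct, and then implement it in linear time. The implementation skips idle rounds by means of target levels, as the subroutine {\sc Fix-Level} of~\cite{BHN19} does. Our weights grow by factors of $2$ rather than $1+\epsilon$, and our sets become exactly tight, so the running time needs an additional argument.

\begin{figure}[htbp]
\centerline{\framebox{\begin{minipage}{5.7in}
\begin{tabbing}
01. \ \ \= Make every $e\in X$ unfrozen, with $w(e)\leftarrow2^{-k}$.\\
02. \> {\sc For} rounds $j=k$ down to $1$:\\
03. \> \ \ \ \ \ \ \= {\sc For} every unfrozen element $e$, one at a time:\\
04. \> \> \ \ \ \ \ \ \= Increase $w(e)$ by the minimum of $2^{-j}$ and $\min_{s\ni e}\,(\rho_s-w(s\cap X))$.\\
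05. \> \> {\sc For} every unfrozen element $e$ that lies in a tight set:\\
06. \> \> \> Freeze $e$, set $\ell(e)\leftarrow j$, and let $\sigma(e)$ be a tight set containing $e$.
\end{tabbing}
\end{minipage}}}
\caption{The subroutine {\sc Fill}$(k,X,\rho)$.}
\label{fig:fill}
\end{figure}

\begin{claim}
\label{cl:round}
At the start of round $j$, every unfrozen element has weight $2^{-j}$ and lies in no tight set. All elements are frozen at the end, and parts (1)--(3) of Lemma~\ref{lem:fill} hold.
\end{claim}

\begin{proof}
The first assertion holds for $j=k$ by the hypothesis of Lemma~\ref{lem:fill}. Line 04 never exceeds a capacity, which gives part (2). An element that gains less than $2^{-j}$ in round $j$ lies in a tight set, and is frozen in that round. So the elements that stay unfrozen have weight $2^{1-j}$ and lie in no tight set. This proves the first assertion by induction, and it also gives part (1).

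An element that stayed unfrozen after round $1$ would have weight $1$. Its sets have capacity at most $1$ and would be tight, which is a contradiction. Finally, suppose that $e$ is frozen in round $j$. Then $\sigma(e)$ is tight, and all its elements in $X$ are frozen by the end of that round, at levels $\ge j$. This is part (3).
\end{proof}

\paragraph{Implementation:}
For each set $s$ we keep a doubly linked list of its unfrozen elements, their number $\deg(s)$, and the amount $\rho'(s)$ by which $\rho_s$ exceeds the total weight of its frozen elements. The common weight of the unfrozen elements is kept implicitly. If $\deg(s)>0$, then Claim~\ref{cl:round} shows that
\begin{equation}
\label{eq:slack}
\deg(s)\cdot2^{-j}<\rho'(s)\le1\qquad\text{at the start of round } j .
\end{equation}
Define the {\em target level} $\lambda(s)$ of such a set as the largest $i$ with $\deg(s)\cdot2^{1-i}\ge\rho'(s)$. By~\eqref{eq:slack}, we have $1\le\lambda(s)\le j$. Call $s$ {\em critical} in round $j$ if $\lambda(s)=j$.

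A set that is not critical stays strictly below its capacity even if all its unfrozen elements double their weights. So lines 04 and 05 can ignore it. In particular, a round without critical sets only doubles the implicit weight, and can be skipped.

We keep the sets with $\deg(s)>0$ in buckets by target level, with a bit vector that marks the nonempty buckets. The highest nonempty bucket gives the next round $j$ to execute, and it contains exactly the critical sets of that round. We execute the round as follows.
\begin{itemize}
\item Scan the lists of the critical sets, and record for each element found the critical sets that contain it.
\item Run lines 03--06 on these elements, looking only at critical sets. The unused capacity of a critical set starts at $\rho'(s)-\deg(s)2^{-j}$, and is updated after each increase. Every other unfrozen element doubles its weight implicitly.
\item For each newly frozen element and each set $s$ containing it, update the list of $s$, $\deg(s)$ and $\rho'(s)$. Then move each of these sets to its new bucket, or remove it from the buckets if $\deg(s)=0$.
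\end{itemize}
The target levels of all other sets are unchanged, since they depend only on $\deg(s)$ and $\rho'(s)$. All lists and buckets are empty when the subroutine ends. So a call needs to initialize only the data of the sets that meet $X$.

\paragraph{Runtime analysis:}
The initialization and the freezing take $O(f)$ time per element. The remaining work in round $j$ is proportional to the sum of $\deg_j(s)$ over the critical sets $s$, where the subscript denotes the value at the start of round $j$.

Fix a set $s$, and let $j$ be the first round in which it is critical. Then $\rho'_j(s)\le2^{1-j}\deg_j(s)$. For every later round $i<j$, inequality~\eqref{eq:slack} gives
\[
\deg_i(s)\ \le\ 2^i\rho'_i(s)\ \le\ 2^i\rho'_j(s)\ \le\ 2^{\,i-j+1}\deg_j(s).
\]
Hence $\sum_{i\le j}\deg_i(s)\le3\deg_j(s)\le3\,|s\cap X|$. Summing over all sets gives at most $3f|X|$. The total time is therefore $O(f|X|+1)$, which completes the proof of Lemma~\ref{lem:fill}.

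\end{document}
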